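\documentclass[reqno]{amsart}
\usepackage{hyperref,amsthm,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\diag}{\operatorname{diag}}

\title[Solving random equations with linear memory]{The number of random
equations needed to solve a linear system with linear memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how many noisy random equations are needed to solve a linear system by
an algorithm that, like the randomized Kaczmarz algorithm, reads each equation
once and stores few vectors. For Gaussian rows in $n$ unknowns whose covariance
has condition number $n^K$, we prove that the answer is $n^{\Theta(\sqrt K)}$.
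The lower bound applies to every algorithm with $n^{1+\delta}$ bits of memory,
where $\delta=\delta(K)>0$, and the upper bound uses $O(n\log n)$ bits. In
contrast, $2n$ equations suffice with quadratic memory, and the guarantees for
Kaczmarz algorithms require $n^{\Theta(K)}$.
\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{Introduction}
Let $x\in\R^n$ be unknown, and suppose that equations arrive one at a time:
\begin{equation}\label{model}
\tilde b_k=\langle a_k,x\rangle+\varepsilon_k,\qquad
a_k\sim\cN(0,\Sigma),\quad \varepsilon_k\sim\cN(0,\sigma^2),
\end{equation}
where all the $a_k$ and $\varepsilon_k$ are independent. The relaxed Kaczmarz
algorithm with learning rate $\alpha_k$ is
\begin{equation}\label{rk}
x_{k+1}=x_k+\alpha_k\frac{\tilde b_k-\langle a_k,x_k\rangle}{\|a_k\|^2}a_k .
\end{equation}
It stores a single vector, but it is slow when the condition number $\kappa$ of
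$\Sigma$ is large. Marshall and Mickelin \cite{MM} optimized the schedule
$\alpha_k$ and raised the question of what adaptive learning rates and block
methods can add. We consider all such modifications at once. We determine, up to
an absolute constant in the exponent, the number of equations needed by the best
algorithm that stores few vectors, see Theorem \ref{thm1}.

\subsection{Background}
Strohmer and Vershynin \cite{SV} proved that, on a consistent system, the mean
squared error of the randomized Kaczmarz algorithm contracts by $1-\eta$ per
step. In the model \eqref{model}, the parameter $\eta$ corresponds to
$\lambda_{\min}(\Sigma)/\operatorname{tr}\Sigma\le1/\kappa$. With noise, this
contraction stops at a positive error \cite{Needell}. The schedule of \cite{MM}
removes that floor, as do tail averaging \cite{EGW} and the schedule of
\cite{Whiting}. Each of these guarantees needs at least of order $\kappa$
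equations to halve the initial error. Momentum reduces the dependence to
$\sqrt\kappa$ \cite{LW,Jain}.

Least squares has no such dependence on $\kappa$, but it stores about $n^2$
numbers. Sharan, Sidford, and Valiant \cite{SSV} conjectured that this tradeoff
is unavoidable: for $\kappa$ polynomial in $n$, any algorithm that recovers $x$
to constant accuracy should need $\Omega(n^2)$ bits or
$n\cdot\operatorname{poly}(\kappa)$ equations.

\subsection{Related work}
Raz \cite{Raz} proved that solving random equations over $\mathbb F_2$ takes
quadratic memory or exponentially many equations. For Gaussian equations, the
published lower bounds that we know concern $\Sigma=I$ and a small target error
$\epsilon$. With subquadratic memory, $\Omega(n\log\log(1/\epsilon))$ equations
are needed \cite{SSV}, and this was recently improved to
$\Omega(n\log(1/\epsilon))$ for exact equations \cite{OpenAI}. Quadratic space
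bounds for streams chosen by an adversary appear in \cite{DKS}. Tradeoffs
between memory and queries in nonsmooth convex optimization are proved in
\cite{MSSV,Blanchard,MNS}. Lower bounds for matrix--vector products with
unrestricted memory are proved in \cite{Chewi,DEM}.

We use several known ideas. The hard covariance has many separated scales, as in
the problems solved in \cite{BSLS}, and a recursion over scales also drives
\cite{Blanchard}. Revealing whatever is predictable until the rest is smooth is
the density-restoring method of lifting theorems \cite{GPW}. Lemma
\ref{krylov} is a version of the block Krylov reduction of \cite{Chewi}. Our
algorithm makes estimates reproducible by the random rounding of Saks and Zhou
\cite{SZ}, and it uses modular arithmetic to do linear algebra in linear space,
as in \cite{LNY}.

\subsection{Summary of main contributions}
For the model \eqref{model} with $\kappa\le n^K$, we show the following:
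\begin{itemize}
\item Every algorithm with nearly linear memory needs $n^{c\sqrt K}$ equations.
So no single polynomial in $n$ suffices for all polynomially conditioned
systems.
\item An algorithm with $O(n\log n)$ bits succeeds with $n^{C\sqrt K}$
equations. For large $K$, this beats any fixed power of $n^K$.
\item The lower bound rests on a simulation. An algorithm with little memory can
use the next smaller scale of $\Sigma$ only through a few linear queries per
$n^{1/10}$ steps, and this slowdown multiplies across scales.
\end{itemize}

\subsection{Main result}\label{mainresult}
Let $\mathcal P(n,K)$ be the set of systems \eqref{model} such that
$$
n^{-K}I\preceq\Sigma\preceq I,\qquad 1\le\|x\|\le n,\qquad 0\le\sigma\le n^{-K}.
$$
An \emph{algorithm with $S$ bits} has a state in $\{0,1\}^S$. It reads each
equation exactly and then updates its state by an arbitrary measurable rule,
which may be random and may depend on the time. Its output $\hat x$ is a function
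of the final state. Let $N(n,K,S)$ be the least number of equations with which
such an algorithm achieves $\|\hat x-x\|\le\|x\|/2$, with probability at least
$2/3$, on every system in $\mathcal P(n,K)$.

\begin{theorem}\label{thm1}
For every $K\ge8000$ there are $\delta>0$ and $C_K$ such that, for all
sufficiently large $n$ and all $S$ with $C_Kn\log n\le S\le n^{1+\delta}$,
\begin{equation}\label{result}
n^{\sqrt K/1000}\le N(n,K,S)\le n^{12\sqrt K}.
\end{equation}
\end{theorem}

The proof is given in \S\ref{proofmain}.

\begin{remark}[Interpreting Theorem \ref{thm1}]
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item With $\kappa=n^K$, the theorem reads
$N=\exp\big(\Theta(\sqrt{\log n\,\log\kappa})\big)$. We have not optimized the
constants.
\item The obstacle is memory alone. Least squares on $2n$ equations has mean
squared error $\sigma^2\operatorname{tr}(\Sigma^{-1})/(n-1)\le2n^{-K}$.
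\item The lower bound is not caused by the precision of the data. An equation,
or the solution, fits in $O(n\log n)$ bits to any polynomial accuracy, and the
algorithm may store polynomially many of them.
\end{enumerate}
\end{remark}

\subsection{Corollaries of the main result}
The first corollary covers \eqref{rk} with any scheduled or adaptive learning
rate. It also covers momentum, averaging, diagonal preconditioning, and blocks of
$n^{o(1)}$ rows.

\begin{corollary}[No polynomial bound]\label{cor1}
For every $A>0$ there are $K$ and $\gamma>0$ with the following property. For
large $n$, every method that stores at most $n^\gamma$ vectors in $\R^n$ with
$O(\log n)$-bit entries needs more than $n^A$ equations on $\mathcal P(n,K)$.
This remains true for $\sigma=0$ if the method reads the data rounded to
multiples of $n^{-D}$, for any fixed $D$.
\end{corollary}

\begin{corollary}[No fixed power of the condition number]\label{cor2}
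Let $\gamma>0$, let $K$ be large in terms of $\gamma$, and put $\kappa=n^K$. For
large $n$, all systems in $\mathcal P(n,K)$ can be solved to error $o(1)$ with
$O(n\log n)$ bits and $\kappa^\gamma$ equations. Hence the conjecture of
\cite{SSV} cannot hold with an exponent independent of $K$.
\end{corollary}

\section{Proof of Theorem \ref{thm1}}\label{proofmain}
The proof has five steps:
\begin{itemize}
\item Step 1 (\S\ref{step1}). We build hard systems by alternating two
operations, a filter and a mask, and reduce the lower bound to three
propositions.
\item Step 2 (\S\ref{step2}). We show that few independent queries pass through
a filter.
\item Step 3 (\S\ref{step3}). We show that a random matrix about which little is
remembered hides small perturbations, except in a few directions.
\item Step 4 (\S\ref{step4}). We deduce that a block of masked samples is worth
only a few queries.
\item Step 5 (\S\ref{step5}). We give the algorithm.
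\end{itemize}

Throughout, $K$ is fixed, $n$ is large, and implied constants may depend on $K$.
We omit integer parts. Each occurrence of $G$ or $G'$ is a fresh standard Gaussian
matrix. We write $P_W$ for orthogonal projection onto $W$, and $|\mu|$ for the
total variation norm of a measure. A replacement \emph{costs} $\delta$ if it
changes a law by at most $\delta$ in total variation. Conditional laws are taken
in jointly measurable versions.

Two standard facts are used repeatedly. For $r\le b$, the singular values of an
$r\times b$ matrix $G$ lie within $\sqrt r+t$ of $\sqrt b$, except with
probability $2e^{-t^2/2}$ \cite{Vershynin}. Second, in dimension $O(n^2)$, shifting
$G$ by $E$ with $\|E\|_F\le\delta\le n^{-3}$ costs at most $\delta$, and it
multiplies the density by $1+O(n^2\delta)$ outside a set of mass $e^{-n^3}$. We
call this a \emph{Gaussian shift}.

\subsection{Step 1: the hard systems}\label{step1}
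Set $m=\lfloor\sqrt{K/2000}\rfloor\ge2$ and
$$
B=n^{1/10},\qquad J=8B^6,\qquad \theta=n^{-20m},\qquad \rho=\theta^9,\qquad
\zeta=n^{-2K}.
$$
Any smaller fixed power of $n$ works equally well for $\zeta$. Define the nodes
$$
t_j=J^{-2}\sec^2\phi_j\in[J^{-2},1],\qquad \phi_j=\frac{\pi(j-1)}{2J},\qquad
1\le j\le J.
$$
From a covariance $\Gamma$ on $\R^q$ we form covariances on $\R^{p+q}$ in two
ways.
\begin{itemize}
\item The \emph{filter} is
$\mathsf F_U(\Gamma)=U\diag(D,\rho^2\Gamma)U^T$. Here $U$ is a Haar orthogonal
matrix, and $D$ is a fixed $p\times p$ diagonal matrix whose entries are nodes,
each occurring at least $\nu=\lfloor p/J\rfloor$ times.
\item The \emph{mask} $\mathsf M_H(\Gamma)$ is the covariance of
$(z,\ Hz+\rho y+\sqrt2\,\zeta g)$. Here $z$ and $g$ are standard Gaussian,
$y\sim\cN(0,\Gamma)$, the three are independent, and $H$ is uniform among
$q\times p$ matrices with orthonormal rows.
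\end{itemize}
We call $\R^q$ the inner space.

Take $\delta=10^{-4}15^{-2m}$ in Theorem \ref{thm1}. Let $d_1=n+1$ and
$R_1=n^\delta$. For $i\le2m$ let $R_{i+1}=R_i^{15}$, and let $d_{i+1}=d_i/2$ for
odd $i$ and $d_{i+1}=d_i/R_i^{12}$ for even $i$. Thus $R_i\le n^{1/10000}$ and
$d_i\ge n^{0.99}$. With independent parameters, define $\Gamma_i$ on $\R^{d_i}$ by
$$
\Gamma_{2m+1}=\mathsf F_U(\zeta^2),\qquad
\Gamma_i=\begin{cases}\mathsf F_{U_i}(\Gamma_{i+1}),&i\text{ odd},\\
\mathsf M_{H_i}(\Gamma_{i+1}),&i\text{ even},\end{cases}
$$
where the last filter has $q=1$. Then $n^{-O(1)}I\preceq\Gamma_i\preceq3I$ and
$\Gamma_1\preceq I$.

If $\zeta$ is replaced by $0$, then $\Gamma_i$ has a one-dimensional kernel,
spanned by a unit vector $v_i$. We have $v_i=\mathcal I_iv_{i+1}$, where
$\mathcal I_i$ is the isometry $v\mapsto U_i(0,v)$ or
$v\mapsto(-H_i^Tv,v)/\sqrt2$. Each operation multiplies the least nonzero
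eigenvalue by at least $\rho^2/4$, so this eigenvalue is at least $n^{-1000m^2}$.
Restoring $\zeta$ adds a positive semidefinite matrix of norm $O(\zeta^2)$.

The hard system is $(a,\tilde b)\sim\cN(0,\Gamma_1)$. Since this vector is
Gaussian, it has the form \eqref{model}. Write $v_1=\omega\,(x^0,-1)$. As $v_1$ is
uniform on the sphere, $n^{-0.9}\le|\omega|\le n^{-0.1}$ with probability
$1-o(1)$. In that case $\Sigma\succeq n^{-1000m^2}\omega^2I\succeq n^{-K}I$, and
$$
\sigma^2+(x-x^0)^T\Sigma(x-x^0)=\E(\tilde b-\langle a,x^0\rangle)^2=O(n^2\zeta^2).
$$
Hence the system lies in $\mathcal P(n,K)$ and $\|x-x^0\|=o(1)$. If
$\|\hat x-x\|\le\|x\|/2$, then $\hat v=(\hat x,-1)$ satisfies
$|\langle\hat v,v_1\rangle|\ge\|\hat v\|/2$.

To set up an induction we give the algorithm more power. A \emph{query algorithm
for $\Gamma_i$} is a finite-state algorithm that at each step, as a function of
the time and its state, makes one of two kinds of query:
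\begin{itemize}
\item a \emph{tilted query} $w\in\R^{d_i}$, answered by a sample from
$\cN(\Gamma_iw,\Gamma_i)$;
\item a \emph{block query}, answered by $B$ independent samples from
$\cN(0,\Gamma_i)$.
\end{itemize}
A tilted query is \emph{legal} if $w^T\Gamma_iw\le\Lambda_i^2$, where
$\Lambda_i=n^i\theta^{-2}\le\theta^{-3}$. The algorithm \emph{succeeds} if all its
queries are legal and its output $\hat v\ne0$ has
$|\langle\hat v,v_i\rangle|\ge\|\hat v\|/2$. Probabilities include the randomness
of $\Gamma_i$. Reading an equation is the tilted query $w=0$.

\begin{proposition}\label{propF}
Let $i<2m$ be odd. An algorithm for $\Gamma_i$ with $d_iR_i$ bits and $T\le n^m$
queries, all tilted, yields one for $\Gamma_{i+1}$ with $d_{i+1}R_{i+1}$ bits and
$(T/B+1)R_i^3$ queries. The success probability drops by $o(1)$.
\end{proposition}

\begin{proposition}\label{propM}
Let $i$ be even. An algorithm for $\Gamma_i$ with $d_iR_i$ bits and $T\le n^m$
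queries yields one for $\Gamma_{i+1}$ with $d_{i+1}R_{i+1}$ bits and $TR_i^6$
queries, all tilted. The success probability drops by $o(1)$.
\end{proposition}

\begin{proposition}\label{propB}
An algorithm for $\Gamma_{2m+1}$ with fewer than $B$ queries, all tilted,
succeeds with probability $o(1)$.
\end{proposition}

These statements imply the lower bound. Suppose that $N\le B^m$ equations
suffice. Applying the first two propositions $m$ times each gives an algorithm
for $\Gamma_{2m+1}$ with success probability at least $2/3-o(1)$. It makes at most
$(m+1)\prod_{i\le2m}R_i^6<B$ queries, contrary to the third proposition. Hence
$N>B^m\ge n^{\sqrt K/1000}$.

In the first two propositions, the new algorithm knows $U_i$ or $H_i$, simulates
the old algorithm, and outputs $\mathcal I_i^T\hat v$. We bound its loss on
average over $U_i$ or $H_i$ and then fix the best value. It stores an answer by
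storing its cell in a grid of mesh $n^{-O(1)}$, which takes $O(d_{i+1}\log n)$
bits. When an exact answer is needed, it draws a uniform point of that cell.
Because $\Gamma_{i+1}\succeq n^{-O(1)}I$, this costs at most $\theta$ for a fine
enough grid.

\subsection{Step 2: the filter}\label{step2}
The nodes discretize the harmonic measure of a half-line seen from $0$. This is
why no polynomial can be large at $0$ and small at the nodes.

\begin{lemma}\label{harmonic}
Let $\psi\ge1$ be a polynomial on $\R$ of degree at most $\Delta=2B^2$, and let
$\alpha=J^{-1}\sum_j\log\psi(t_j)$. Then $\log\psi(0)\le2\alpha+1$.
\end{lemma}

\begin{proof}
Let $f(\phi)=\log\psi(J^{-2}\sec^2\phi)$. The polynomial
$y\mapsto\psi(J^{-2}(1+y^2))$ equals $\psi(0)$ at $y=\sqrt{-1}$. The Poisson
inequality for its logarithm gives $\log\psi(0)\le\frac2\pi\int_0^{\pi/2}f$.

The nodes are $J^{-4}$-separated, and $\psi(t_j)\le e^{2\alpha}$ at half of them.
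Lagrange interpolation at $\Delta+1$ such nodes gives
$f(\phi)\le2\alpha+O(\Delta\log(J\sec\phi))$. So $[\phi_J,\pi/2]$ contributes
$O(\alpha+\Delta\log J)/J$ to the integral. On $[0,\phi_J]$ the function $f$ has at
most $\Delta$ monotone pieces, so its variation is
$O(\Delta(\alpha+\Delta\log J))$. Comparing with the Riemann sum,
$\log\psi(0)\le\alpha+O(\Delta(\alpha+\Delta\log J)/J)$. This suffices because
$J=\Delta^3$.
\end{proof}

\begin{lemma}\label{krylov}
Fix $\Gamma\preceq3I$, and let an algorithm start from a fixed state and make at
most $B$ tilted queries to $\mathsf F_U(\Gamma)$. One can construct independent
standard Gaussian $\nu\times2B$ matrices $G_1,\dots,G_J$, diagonal matrices
$S_j\succeq I$, and a $q\times2B$ matrix $Y$ with the following property. For each
query $w$ not preceded by an illegal one, there is a polynomial
$\mathbf p:\R\to\R^{2B}$ of degree at most $B$ such that
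\begin{itemize}
\item the inner part of $U^Tw$ is $Y\mathbf p(0)$;
\item the first $\nu$ coordinates of $U^Tw$ at the node $t_j$ are
$G_jS_j\mathbf p(t_j)$.
\end{itemize}
Except with probability $e^{-n^2}$, each column of $Y$ is either a standard
Gaussian vector or has norm at most $1$, and $\|Y\|\le n^3$.
\end{lemma}

\begin{proof}
Reveal $U^T$ on the span $V$ of the queries and answers so far. Given this and the
noise in those answers, $U$ is uniform among the extensions. For a new query $w$,
the vector $U^TP_{V^\perp}w$ therefore has a uniform direction in $(U^TV)^\perp$.
Generate this direction by projecting a fresh standard Gaussian vector $h$. Write
$U^Tw=(u,w')$ and $D_0=\diag(D,0)$. The answer, multiplied by $U^T$, is
$D_0U^Tw+h'/J$, where
$$
h'=J\,(D^{1/2}g,\ \rho^2\Gamma w'+\rho y)
$$
with fresh $g\sim\cN(0,I)$ and $y\sim\cN(0,\Gamma)$. Now reveal $U$ on this vector.

By induction, $U^TV$ lies in the span of the vectors $D_0^kh_l$ with $k\le B$,
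where $h_1,\dots,h_{2B}$ list the vectors $h$ and $h'$. Their coordinates at $t_j$
are independent Gaussians of variance $1$ or $J^2t_j\ge1$, which defines $G_j$ and
$S_j$. Their inner parts form $Y$. For a legal query,
$\|\rho^2\Gamma w'\|\le2\rho\theta^{-3}$, so the inner part of $h'$ has norm at
most $1$ when $\|y\|\le n^2$. From the first illegal query on, give $h'$ zero
inner part.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
Treat $\hat v$ as a last query. Scale it so that
$J^{-1}\sum_j\|\mathbf p(t_j)\|^2=1$. Lemma \ref{harmonic} with
$\psi=1+\|\mathbf p\|^2$, together with Jensen's inequality, gives
$\|\mathbf p(0)\|\le4$. With probability $1-o(1)$, we have $\|Y\|=O(\sqrt B)$ and
all singular values of all $G_j$ exceed $\sqrt\nu/2$. Then
$\|\hat v\|^2\ge J\nu/4\ge n^{0.9}$, whereas
$|\langle\hat v,v_{2m+1}\rangle|=O(\sqrt B)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propF}]
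Write $d=d_i$, $R=R_i$, $\Gamma=\Gamma_{i+1}$, and $\tau=n^4\Lambda_i$. Divide the
run into epochs of $B$ queries. In each epoch keep a list $w'_1,w'_2,\dots$, which
starts empty. Call a query with $U^Tw=(u,w')$ \emph{special} if
$$
w'^T\Big(\tau^2I+\sum_lw'_lw_l'^T\Big)^{-1}w'>1,
$$
and in that case append $w'$ to the list.

\emph{There are few special queries.} Fix $\Gamma$ and the state at the start of
the epoch. Suppose that $k=100R$ special queries occur before any illegal one. Each
at least doubles $\det(I+\tau^{-2}\sum w'_lw_l'^T)$. Let $\mathbf P(t)$ be the
$2B\times k$ matrix of their polynomials from Lemma \ref{krylov}, divided by
$n\Lambda_i$. Put $\psi=\det(I+\mathbf P^T\mathbf P)$. Since $\|Y\|\le n^3$, we
have $\psi(0)\ge2^k$. Legality gives $\|u\|\le J\Lambda_i$, so
$\|G_jS_j\mathbf P(t_j)\|\le1$. Hence
$$
\psi(t_j)\le\xi_j:=\det\big(I+(G_j^TG_j)^{-1}\big),
$$
and Lemma \ref{harmonic} gives $\sum_j\log\xi_j\ge J(k\log2-1)/2$.

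Now $\xi_j$ is the sum of the principal minors of $(G_j^TG_j)^{-1}$. A minor of
order $l$ is a product of $l$ independent inverse chi-square variables, each with
more than $\nu-2B$ degrees of freedom. Each factor has $L^{\nu/4}$ norm at most
$4/\nu$, so $\|\xi_j\|_{\nu/4}\le(1+4/\nu)^{2B}\le2$. By independence and Markov's
inequality, the event has probability at most $e^{-dk/50}+e^{-n^2}$. Summing over
the $2^{dR}$ initial states, we find that in the actual run an epoch contains $k$
such queries with probability at most $e^{-d}$.

\emph{Simulation.} Given $U$, answering a query only requires a sample from
$\cN(\rho\Gamma w',\Gamma)$. Once the list has been updated,
$w'=\sum_lc_lw'_l+e$ with $\|c\|\le1$ and $\|e\|\le\tau$. Dropping $e$ costs at
most $2\rho\tau\le\theta$. Call a stretch of queries with the same list a
\emph{segment}. Let $W$ be the matrix with columns $\rho w'_l$.

At the start of a segment, make the tilted queries $\sqrt{B+1}\,\rho w_l'$, and
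then one block query. These are legal if the original queries were. The tilted
answers form a matrix $X=\Gamma WC+\Gamma^{1/2}G$ with $C=\sqrt{B+1}\,I$. To produce
a sample with mean $\Gamma Wc$, take an unused sample $y$ from the block. Multiply
$[X,y]$ on the right by an orthogonal matrix whose last column is
$(C^{-1}c,\sqrt{1-\|C^{-1}c\|^2})$. The last column of the product is the desired
sample. The other columns form a new $X$, whose noise is independent of that
sample and in which $CC^T$ has decreased by $cc^T$. Thus $CC^T\succeq I$
throughout, and the whole segment is simulated within the block step.

An epoch takes at most $(k+1)^2\le R^3$ queries. Between steps we store the
current state and time, at most $k$ answers, and the states and times at which the
special queries were made. This takes $O(dR^2)\le d_{i+1}R_{i+1}$ bits. The total
loss is $O(n^{m+1}\theta)$.
\end{proof}

\subsection{Step 3: a masking lemma}\label{step3}
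In this step, the integers $r,b,p,h,k\ge1$ and the number $\lambda$ satisfy
$$
r,b\le\frac h{\log^2n},\qquad \sqrt n\le h,\qquad kh\le\frac p{\log n},\qquad
p\le n,\qquad n^{-O(1)}\le\lambda\le n^{-2}.
$$
Let $H$ be uniform among $r\times p$ matrices with orthonormal rows. For
$X\in\R^{r\times b}$ and a standard Gaussian $p\times b$ matrix $Z$, define
\begin{align*}
\mathsf P_{H,X}&=\text{law of }H^T(X+\lambda G)+(I-H^TH)G',\\
\mathsf P'_{H,X}&=\text{law of }(Z,\ HZ+X+\lambda G).
\end{align*}

\begin{lemma}\label{mask}
Let $s$ be a random variable, jointly distributed with $H$, with at most $e^{kp}$
values.

\emph{(a)} There is a subspace $W=W(H,s)\subset\R^r$ of dimension at most $k$, with
$n^{O(kr)}$ possible values, that has the following property. Let
$\gamma\le n^{-20}$. For each value of $(s,W)$, choose $X$ with $\|X\|\le3\sqrt h$
and a family $\mathcal F$ of at most $e^{h/10}$ pairs $(g,E)$. Here $g$ is a
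function with values in $[0,1]$, $\|E\|_F\le\gamma$, and $P_WE=0$. Then
\begin{equation}\label{maskeq}
\E\max_{(g,E)\in\mathcal F}
\big(\mathsf P_{H,X+E}\,g-\mathsf P_{H,X}\,g-\mathsf Q\,g\big)_+\le e^{-h/2},
\end{equation}
where $\mathsf Q$ is a positive measure of mass at most $n^{18}\gamma$ that depends
only on $H,W,X,\gamma$.

\emph{(b)} The same holds for $\mathsf P'$ in place of $\mathsf P$, with $X=0$.
\end{lemma}

\begin{proof}
\emph{Construction of $W$.} Put $L=n^{15}$ and $\beta=n^{-3p}$, and let $[u]$ be
the point of $\mathbb Z^p$ nearest to $u$. For each subspace $W$, fix an
orthonormal basis of $W^\perp$. A \emph{label} is a point $w$ of the lattice
generated by this basis with $L\le\|w\|\le2n/\lambda$. There are
$n^{O(r)}=e^{o(h)}$ labels.

Let $\mu$ be a law for $H$ under which $H^TP_W$ is constant, and let $Z$ be an
independent standard Gaussian $p\times100h$ matrix. The \emph{list} of $w$ consists
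of the values of $[H^Tw]$ that have conditional probability at least $\beta$ given
$(Z,HZ)$. It has at most $1/\beta$ elements. Say that $w$ is \emph{exposed} at $H$
if $[H^Tw]$ is on the list with probability at least $e^{-h}$ over $Z$.

Start with $W=0$, and let $\mu$ be the law of $H$ given $s$. If a label is exposed
at $H$, add the first such $w$ to $W$. Condition $\mu$ on this choice and on the
value of $H^Tw$, and repeat. Stop when no label is exposed or $\dim W=k$.

\emph{The dimension rarely reaches $k$.} Fix a value of $s$ and labels
$w_1,\dots,w_k$. The law used at stage $l$ is then a function of
$H^Tw_1,\dots,H^Tw_{l-1}$. Let $\mathcal E$ be the set of $H$ at which each $w_l$ is
exposed at its stage. Use independent matrices $Z_1,\dots,Z_k$ for the $k$ stages,
and let $\mathcal Z$ be the span of all their columns. For each $H$ we have
$\|HP_{\mathcal Z}\|\le1/2$, except with probability $e^{-cp}$ for an absolute
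$c>0$. So for $H\in\mathcal E$, with probability at least $e^{-hk}/2$, this bound
holds and every $[H^Tw_l]$ is on its list.

Now let $H$ be uniform. Condition on all the pairs $(Z_j,HZ_j)$ and on $H^Tw_j$
for $j<l$. This determines the $l$th list. The conditional law of $H^Tw_l$ is
invariant under rotations fixing $\mathcal Z$ and these earlier vectors. The labels
are orthogonal, so if $\|HP_{\mathcal Z}\|\le1/2$, the distance from $H^Tw_l$ to the
fixed subspace is at least $L/2$. That subspace has codimension greater than
$p/2+1$. The chance of landing on the list is therefore at most
$\beta^{-1}(2\sqrt p/L)^{p/2}\le n^{-4p}$. Hence
$\mathbb P(\mathcal E)\le2e^{hk}n^{-4pk}$. Summing over $s$ and the labels shows
that $\dim W=k$ with probability at most $e^{-p}$.

\emph{Averaging one entry changes almost nothing.} Fix a stage with law $\mu$. Let
$\mu'\le\mu$ be a measure carried by the $H$ with no exposed label, and put
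$\mu'_X=\int\mathsf P_{H,X}\,d\mu'$. Choose a real function $\chi$ with
$0\le\hat\chi\le1$, $\hat\chi=1$ on $[-1,1]$, and
$|\chi(t)|+|\chi'(t)|=O(e^{-\sqrt{|t|}})$. The inverse Fourier transform of a
suitable Gevrey bump function will do. Put $\chi_L(t)=2L\chi(2Lt)$. Let $E_0$ have
one nonzero column, equal to a unit vector $e\in W^\perp$. We claim that
\begin{equation}\label{reproduce}
\Big|\mu'_X-\int\mu'_{X+tE_0}\,\chi_L(t)\,dt\Big|\le e^{-0.9h}
\qquad\text{if }\|X\|\le4\sqrt h .
\end{equation}

First, the other $b-1$ columns can be generated from $(Z,HZ)$ without knowing $H$.
Let $X'$ be the corresponding columns of $X+\lambda G$. Except with probability
$O(e^{-h})$, all singular values of $HZ$ exceed $\|X'\|$. Then $(HZ)^+X'$ has norm
at most $1$. By adding columns from the kernel of $HZ$ we obtain a matrix $Q$ with
orthonormal columns and $HZQ=X'$. The matrix $ZQ=H^TX'+(I-H^TH)ZQ$ has the required
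law. So it suffices to prove \eqref{reproduce} for a single column $\xi$ of $X$,
conditionally on $(Z,HZ)$.

Discard the pairs $(H,Z)$ for which some $[H^Tw]$ is on its list. Since no label is
exposed, they have mass at most $e^{o(h)-h}$. What remains, given $(Z,HZ)$, is a
subprobability measure $\pi$ under which every value of every $[H^Tw]$ has mass less
than $\beta$. Given $H$, the column has Fourier transform
$e^{\sqrt{-1}\langle H\omega,\xi\rangle}\varphi_H(\omega)$, where
$$
\varphi_H(\omega)=\exp\big(-\tfrac12\lambda^2\|H\omega\|^2
-\tfrac12\|(I-H^TH)\omega\|^2\big).
$$
Averaging over $t$ multiplies this by $\hat\chi(\langle H\omega,e\rangle/2L)$. Hence
the Fourier transform of the difference in \eqref{reproduce} is bounded by
$$
\Psi(\omega)=\int\varphi_H(\omega)\,
\mathbf 1\{\|P_{W^\perp}H\omega\|\ge2L\}\,d\pi(H).
$$
The integrand is at most $e^{-n^2/2}$ unless $\|H\omega\|\le n/\lambda$ and
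$\|(I-H^TH)\omega\|\le n$. In that case, if the indicator is $1$, the lattice point
$w$ nearest to $P_{W^\perp}H\omega$ is a label. Moreover $[H^Tw]$ lies within $2n$
of $\omega-H^TP_WH\omega$, a point that does not depend on $H$. Counting labels and
lattice points gives $\Psi\le e^{p}(5n)^p\beta$.

Also $\int\Psi\le(2\pi)^{p/2}\lambda^{-r}\le(2\pi)^{p/2}e^p$. By Plancherel's
theorem, the difference has squared $L^2$ norm at most $(45n)^p\beta$. By
Cauchy--Schwarz, its $L^1$ norm on $[-2n,2n]^p$ is at most
$(180n^2)^{p/2}\beta^{1/2}\le e^{-p}$. Outside this cube, the tails of the Gaussian
and of $\chi_L$ contribute at most $e^{-n}$. This proves \eqref{reproduce}.

\emph{Proof of \emph{(a)}.} Subtracting two instances of \eqref{reproduce} gives,
up to an error of norm $2e^{-0.9h}$,
$$
\mu'_{X+aE_0}=\mu'_X+\int\mu'_{X+tE_0}\,\big(\chi_L(t-a)-\chi_L(t)\big)\,dt .
$$
For $|a|\le\gamma$, the last kernel is bounded in absolute value by
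$\bar\chi(t)=CL^2\gamma e^{-\sqrt{2L|t|}}$, which has integral $O(L\gamma)$. Expand
$E$ in the fixed basis of $W^\perp$, and apply the identity to its at most $rb$
entries in turn. The norm condition in \eqref{reproduce} persists unless some
$|t|>1/n$, and such $t$ have negligible mass. Let $\vartheta$ be the product of the
measures $\delta_0+\bar\chi\,dt$ over the entries, with its atom at the origin
removed. Its mass is at most $n^{17}\gamma$, and
$$
\mu'_{X+E}\,g\le\mu'_X\,g+\int\mu'_{X+E'}\,g\;d\vartheta(E')+O(n^2e^{-0.9h}).
$$
Put $\mathsf Q=\int\mathsf P_{H,X+E'}\,d\vartheta(E')$. For a pair $(g,E)$, let
$\mu'$ be the restriction of $\mu$ to the $H$ that have no exposed label and for
which the expression in \eqref{maskeq} is positive. Sum the resulting bounds over
$\mathcal F$ and over the stages, and add $e^{-p}$ for the event $\dim W=k$. This
proves \eqref{maskeq}, even with $e^{-0.7h}$ on the right.

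\emph{Proof of \emph{(b)}.} Let $f$ be the Gaussian density of $HZ+\lambda G$,
which does not depend on $H$, and put $\alpha=(1+\lambda^2)^{-1}$. Given
$HZ+\lambda G=X$, the law of $Z$ is $\mathsf P_{H,\alpha X}$ with parameter
$\lambda\sqrt\alpha$. Therefore
$$
\mathsf P'_{H,E}\,g=\int f(X-E)\,\mathsf P_{H,\alpha(X-E)}\,g(\cdot,X)\,dX .
$$
The region $\|X\|>3\sqrt h$ contributes at most $e^{-h}$. Elsewhere
$f(X-E)\le(1+O(n\gamma))f(X)$. Apply (a) for each $X$, integrate, and add the extra
$O(n\gamma)$ multiple of $\mathsf P'_{H,0}$ to $\mathsf Q$.
\end{proof}

\subsection{Step 4: the mask}\label{step4}
We prove Proposition \ref{propM}. Write $d=d_i$, $R=R_i$, $q=d/R^{12}$, $p=d-q$,
$H=H_i$, and $\Gamma=\Gamma_{i+1}$.

A tilted query $(w_1,w_2)$ shifts $z$ by $w_1+H^Tw_2$, shifts $g$ by
$\sqrt2\zeta w_2$, and shifts $y$ by $\rho\Gamma w_2$. It is thus simulated exactly by
the inner query $\rho w_2$, which is legal if the original query is.

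Consider a block query at a fixed time of the original run. Let $s$ and $s'$ be the
states before and after it. We will generate $s'$ from $H$, $s$, and at most $R^6$
inner queries. The error will be $O(\theta)$ in total variation, on average over the
actual joint law of $(H,\Gamma,s)$. Coupling the two runs until they first differ
then proves the proposition. The stored answers will take $O(R^5q\log n)$ bits, so the
memory is at most $2dR\le qR^{15}$.

Put $b=d/R^4$ and $h=d/R^2$. Let $W=W(H,s)$ be given by Lemma \ref{mask}(b) with
$r=q$, $k=2R$, and $\lambda=\zeta$. Below, matrices are rounded to fixed nets of mesh
$\zeta\theta^2$ in bounded sets. The nets preserve rank bounds and the property of
having columns in $W^\perp$. Rounding an additive perturbation costs $O(\theta^2)$,
by a Gaussian shift of a term $\zeta G$.

\subsubsection*{Separating the directions in $W$}
Make $100R$ queries $w=0$, and whiten the projections of the answers onto $W$.
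Except with probability $O(\theta)$, this gives a basis matrix $W_1$ of $W$ with
$\frac12I\preceq W_1^T\Gamma W_1\preceq2I$. Query the columns of $\theta^{-2}W_1$,
which are legal, to obtain $M=\Gamma W_1+\theta^2\Gamma^{1/2}G$. With $C=W_1^TM$,
set
$$
\Pi=MC^{-1}W_1^T,\qquad\Gamma'=2M(C+C^T)^{-1}M^T,\qquad
\Gamma''=(I-\Pi)\Gamma(I-\Pi)^T .
$$
Multiply $\Gamma'$ and $\Gamma''$ on both sides by $\Gamma^{-1/2}$. Except with
probability $O(\theta)$, the results are within $O(n\theta^2)$ of the projections onto
the range of $\Gamma^{1/2}W_1$ and its complement. These estimates tolerate rounding
of the stored answers.

So, at cost $O(\theta)$, the $B$ terms $\rho y$ in the block may be replaced by
$Y_0+Y$. Here $Y_0$ is the rounding of a matrix with independent
$\cN(0,\rho^2\Gamma')$ columns. It has rank at most $2R$, and the simulator draws it.
The matrix $Y$ has independent $\cN(0,\rho^2\Gamma'')$ columns. They lie in $W^\perp$,
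and one query $w=0$ yields one sample from their law.

\subsubsection*{An auxiliary experiment}
Fix $s$, $W$, and $Y_0$. The inputs are $Z\in\R^{p\times b}$,
$X,\Omega\in\R^{q\times b}$, and $E\in\R^{q\times B}$, where $\Omega$ and $E$ have
columns in $W^\perp$. Draw $Q$ uniformly among $b\times B$ matrices with orthonormal
columns. Obtain $s'$ by giving the algorithm the block
$$
\big(ZQ,\ (X+\theta^3\Omega)Q+Y_0+E+\zeta G\big).
$$
Given $Z$ and $X$, the law of $s'$ is determined by $Q$ and
$$
\Xi=\Omega Q+\theta^{-3}(E+\zeta P_{W^\perp}G).
$$
For each fixed $(Z,X,\Xi)$, apply Lemma \ref{mask}(a) to the uniform matrix $Q^T$ and
the variable $s'$. The parameters $(r,p,k,h,\lambda)$ are
$(B,\,b,\,2R^5,\,d/R^{10},\,\zeta\theta^{-3})$, and there are $\dim W^\perp$ columns.
The lemma gives a subspace $V\subset\R^B$ of dimension at most $2R^5$, as a function of
$(Z,X,\Xi,Q,s')$. It has $n^{O(R^5B)}=e^{o(h)}$ possible values.

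Let $F^E_V(Z,X,\Omega)$ be the law of $s'$ restricted to the event that this subspace
equals $V$. Define a version that is smoothed off $V$ by
$$
\bar F^E_V=\E_G\,F_V^{\,E+\theta^6P_{W^\perp}G(I-P_V)} .
$$
None of these objects depends on $H$ or $\Gamma$, once $s$, $W$, and $Y_0$ are fixed.

Now take $Z$ standard Gaussian, $X^0=HZ+\zeta G$, $\Omega=P_{W^\perp}G'$, and
$X=X^0-\theta^3\Omega$. Denote the resulting averages, for fixed $H$, by
$\mathcal A_V^E$ and $\bar{\mathcal A}_V^E$. Up to the cost already paid, the true law
of $s'$ is $\E_Y\sum_V\mathcal A^Y_V$.

\subsubsection*{The simulator}
For each $V$ fix a $B\times2R^5$ matrix $O_V$ whose nonzero columns are an orthonormal
basis of $V$. The simulator obtains $2R^5$ samples from $\cN(0,\rho^2\Gamma'')$. It
rounds the matrix they form to $y$, taking $y=0$ if the Frobenius norm exceeds
$n^3\rho$. It then draws $s'$ from the normalization of
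$$
\Phi(y)=\sum_V\bar{\mathcal A}_V^{\,yO_V^T}.
$$
We show that there are positive measures $\nu_1,\nu_2$ of expected mass $O(\theta)$
such that
\begin{gather}
\E_Y\sum_V\mathcal A^Y_V\le\E_Y\sum_V\bar{\mathcal A}^Y_V+\nu_1,\label{one}\\
\E_Y\sum_V\bar{\mathcal A}^Y_V\le(1+\theta)\,\E_y\Phi(y)+\nu_2,\label{two}\\
\max_y|\Phi(y)|\le1+O(\theta)\quad\text{except with probability }O(\theta).
\label{three}
\end{gather}
It follows that the true law is at most $1+O(\theta)$ times the simulated law, plus
$\nu_1+\nu_2$, outside an event of probability $O(\theta)$. This is the required
bound. In what follows we discard events on which a standard Gaussian matrix has
Frobenius norm above $n^2$. Their probability is negligible, even after summing over
$V$.

\subsubsection*{Proof of \eqref{one}}
Let $e(Z,X,\Omega)=\sum_V|(F_V^0-\bar F_V^0)_+|\in[0,1]$. We first claim that
\begin{equation}\label{ideal}
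\E_\Omega\,e(Z,X,\Omega)=O(\theta)\qquad\text{for all fixed $Z$ and $X$},
\end{equation}
where $\Omega=P_{W^\perp}G'$. By convexity we may fix the smoothing noise. So it
suffices to compare $F_V^0$ with $F_V^{E_V}$, where $E_VP_V=0$ and
$\|E_V\|_F\le n^2\theta^6$. Identify $W^\perp$ with a Euclidean space, and change
variables from $\Omega Q$ to $\Xi$. By a Gaussian shift, up to an error $O(\theta)$ we
may take $\Xi$ standard Gaussian and independent of $Q$, and then generate $s'$ and
$V$. For the perturbation $E$, the matrix $\Omega^T$ then has conditional law
$\mathsf P_{Q^T,(\Xi-\theta^{-3}E)^T}$. Apply Lemma \ref{mask}(a) with a single pair for
each $(s',V)$. Its function is the indicator of the set of $\Omega$ on which
$F_V^0(s')>F_V^{E_V}(s')$. The difference is at most
$n^{20}\theta^3+O(\theta)$, which proves \eqref{ideal}.

Let $\Delta$ have $b$ independent $\cN(0,\rho^2\Gamma'')$ columns. Then $\Delta Q$ has
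the law of $Y$ and is independent of $Q$. So averaging over $Y$ is the same as
replacing $\Omega$ by $\Omega+\theta^{-3}\Delta$ and taking $E=0$. Thus \eqref{one}
holds with
$$
\E|\nu_1|\le\E\,e(Z,X^0-\theta^3\Omega,\Omega+\theta^{-3}\Delta)
\le\E\,e(Z,X^0+\Delta-\theta^3\Omega,\Omega)+O(\theta),
$$
by a Gaussian shift of $\Omega$. Put $\Delta_1=\Delta-\theta^3\Omega$ and
$g=e(\cdot,\cdot,\Omega)$. We must bound $\E\,\mathsf P'_{H,\Delta_1}g$. The difficulty
is that $\Delta_1$ depends on $\Gamma$, which is correlated with $H$ given $s$. We
remove $\Delta_1$ in two stages.

First condition on $\Gamma$. Then $H$ is still uniform. Also fix the independent
randomness that generates the inner answers, $Y_0$, $\Delta$, and $\Omega$. Now $g$ and
$\Delta_1$ are functions of $(s,W)$, a variable with at most $e^{2Rp}$ values. Lemma
\ref{mask}(b) for this variable gives a second subspace $W'$ of dimension at most $2R$.
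It allows us to replace $\Delta_1$ by $\Delta_2=P_{W+W'}\Delta_1$, with error
$O(\theta)$. To see this, absorb $\Delta_2$ into the test function and take
$E=\Delta_1-\Delta_2$.

The matrix $\Delta_2$ has rank at most $2R$ and columns in $W^\perp$. After rounding,
the pair $(Y_0,\Delta_2)$ has only $n^{O(Rb)}=e^{o(h)}$ possible values. Now undo the
conditioning, and fix only the Gaussian matrix $G'$ that defines $\Omega$. The maximum
in Lemma \ref{mask}(b) for the original $W$ covers all these values at once. Hence
$$
\E\,\mathsf P'_{H,\Delta_1}g\le\E\,\mathsf P'_{H,0}\,g+O(\theta)
=\E\,e(Z,X^0,\Omega)+O(\theta).
$$
Given $W$, the matrix $\Omega$ is independent of $(s,Y_0,Z,X^0)$. So \eqref{ideal}
completes the proof of \eqref{one}.

\subsubsection*{Proof of \eqref{two}}
Fix $V$ and write $Y=YP_V+Y(I-P_V)$. The second term has norm at most $n^3\theta^9$. A
Gaussian shift absorbs it into the smoothing noise of size $\theta^6$. The first term
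is $(YO_V)O_V^T$, and it has the law of $yO_V^T$ before rounding. The rounding is
absorbed into $\zeta G$. Together the two shifts multiply densities by at most
$1+\theta$ outside a set of mass $e^{-n^2}$. Summing over $V$ gives \eqref{two}.

\subsubsection*{Proof of \eqref{three}}
Fix $Q$ and the smoothing noise. Let $g_V(Z,X')$ be the probability of obtaining $V$
from the inputs $(Z,X'-\theta^3\Omega,\Omega)$ and $E=0$, averaged over $\Omega$. Then
$\sum_Vg_V=1$. A perturbation $E$ has the same effect as adding $\theta^{-3}EQ^T$ to
$\Omega$. So for $\|E\|_F\le n^3\theta^6$, a Gaussian shift bounds the probability of
$V$ under $E$ by $(1+\theta)\,\mathsf P'_{H,EQ^T}\,g_V+e^{-n^2}$.

The perturbations that occur in $\Phi$ are indexed by $(V,y)$, and $g_V$ also depends
on $Y_0$. There are $e^{o(h)}$ such triples. Lemma \ref{mask}(b) gives
$$
\mathsf P'_{H,EQ^T}\,g_V\le\mathsf P'_{H,0}\,g_V+\mathsf Q\,g_V+\epsilon
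$$
for all of them, where $|\mathsf Q|\le\theta$ and $\E\epsilon\le e^{-h/2}$. The measure
$\mathsf Q$ is the same for every $V$. Summing over $V$ gives at most
$1+\theta+e^{o(h)}\epsilon$. Average over $Q$ and the smoothing noise, and apply
Markov's inequality. This proves \eqref{three}, Proposition \ref{propM}, and the lower
bound in Theorem \ref{thm1}.

\subsection{Step 5: the algorithm}\label{step5}
We define a preconditioner that is too large to store, and recompute its entries from
new equations whenever they are needed. Put $\ell=\lceil\sqrt K\rceil$ and
$\gamma=n^{-\ell}$.

\subsubsection*{The preconditioner}
Let $\Psi_0=I$. For $0\le j\le\ell$ let $M_j=\Psi_j^T\Sigma\Psi_j$. Round the entries of
$M_j$ to a grid of mesh $\gamma/(2n)$, shifted by a uniformly random multiple of
$n^{-5}$ times the mesh. Call the result $\tilde M_j$, and store the shift. With
probability $1-o(1)$, every entry of every $M_j$ is at distance at least
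$\gamma n^{-5}$ from the rounding boundaries. Put $A_j=\tilde M_j+\gamma I$, so that
$$
M_j+\tfrac12\gamma I\preceq A_j\preceq M_j+2\gamma I .
$$
Let $A_{j,b}$ be the leading $b\times b$ block of $A_j$. Let $C_j$ be the upper
triangular matrix with entries
\begin{equation}\label{chol}
(C_j)_{ab}=\frac{(A_{j,b}^{-1})_{ab}}{\sqrt{(A_{j,b}^{-1})_{bb}}},\qquad a\le b .
\end{equation}
Then $C_j^TA_jC_j=I$. Round the entries of $C_j$ to multiples of $n^{-2}$, and set
$\Psi_{j+1}=\Psi_jC_j$.

Since $\|C_j^{-1}\|\le2$, this last rounding changes the eigenvalues of
$M_{j+1}=C_j^TM_jC_j$ by factors $1+o(1)$. Hence $M_{j+1}\preceq(1+o(1))I$, and
$$
\frac1{\lambda_{\min}(M_{j+1})}\le(1+o(1))
\Big(1+\frac{2\gamma}{\lambda_{\min}(M_j)}\Big).
$$
As $\gamma^{\ell+1}n^K=o(1)$, the matrix $\Psi=\Psi_{\ell+1}$ satisfies
$\|\Psi^T\Sigma\Psi-I\|=o(1)$.

\subsubsection*{Recomputing it}
To find an entry of $\tilde M_j$, compute the two relevant columns $u,u'$ of $\Psi_j$.
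Then average $\langle a,u\rangle\langle a,u'\rangle$ over $n^{2\ell+12}$ new rows, and
round. By Bernstein's inequality and the choice of the shift, this returns the exact
entry except with probability $e^{-n}$. So repeated calls agree.

By Cramer's rule, \eqref{chol} is a function of at most three minors of $A_j$. After
scaling, these are determinants of integer matrices with entries $n^{O(1)}$. Compute
each modulo $O(n)$ primes larger than $n$, of $O(\log n)$ bits each, and use the Chinese
remainder theorem. Modulo one prime, Newton's identities give the determinant from the
traces of the first $n$ powers. These traces take $n^2$ matrix--vector products, hence
$n^4$ reads of entries, and $O(n\log n)$ bits. So multiplying a vector by $C_j$ or
$C_j^T$ takes $O(n\log n)$ bits and $O(n^7)\le n^8$ reads of $\tilde M_j$.

If $N_j$ is the number of equations used for one entry of $\tilde M_j$, then
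$$
N_j\le n^{2\ell+12}+2n^8\sum_{i<j}N_i,\qquad\text{so}\qquad N_j\le n^{2\ell+12+9j}.
$$
The recursion has depth $\ell+1$, and each level stores $O(n\log n)$ bits.

\subsubsection*{Solving the system}
Starting from $\hat x=0$, repeat
$$
\hat x\leftarrow\hat x+\Psi\Psi^T\frac1{n^2}\sum_k
(\tilde b_k-\langle a_k,\hat x\rangle)a_k,
$$
each time with $n^2$ new equations. Keep all sums to a sufficient accuracy $n^{-O(1)}$.
Except with probability $e^{-n}$, the empirical covariance is within a factor $1+o(1)$
of $\Sigma$, and the average of $\varepsilon_k\Sigma^{-1/2}a_k$ has norm at most
$\sigma$. So each step replaces the error $\|\Sigma^{1/2}(\hat x-x)\|$ by at most half of
itself plus $2n^{-K}$. After $O(\log n)$ steps,
\begin{equation}\label{accuracy}
\|\hat x-x\|\le5n^{-K/2}
\end{equation}
with probability $1-o(1)$. The algorithm reads at most
$n^{11\ell+21}\le n^{12\sqrt K}$ equations. This completes the proof of Theorem
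\ref{thm1}.

\section{Proof of Corollaries}

\subsection{Proof of Corollary \ref{cor1}}
Take $K\ge8000$ with $\sqrt K>1000A$, and take $\gamma=\delta/2$. The method then has at
most $n^{1+\delta}$ bits, so Theorem \ref{thm1} applies.

For the second statement, take $\zeta$ in \S\ref{step1} to be a sufficiently small power
of $n$. The variable $\langle a,x\rangle$ is Gaussian with variance at least $n^{-K}$. So
it rounds differently from $\tilde b$ with probability $O(\sigma(n^D+n^{K/2}))$, and
$\sigma=O(n\zeta)$. With probability $1-o(1)$, the first $n^A$ rounded equations of the
hard system therefore coincide with those of a consistent system.

\subsection{Proof of Corollary \ref{cor2}}
Take $K\ge\max(8000,144/\gamma^2)$. Then $n^{12\sqrt K}\le\kappa^\gamma$, and
\eqref{accuracy} gives the error bound. The class $\mathcal P(n,K)$ contains the
consistent systems with unit solution considered in \cite{SSV}, after their rows are
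scaled so that $\|\Sigma\|=1$.

\section{Discussion}
In this paper, we have shown that the number of random equations needed with nearly
linear memory is $\exp(\Theta(\sqrt{\log n\log\kappa}))$ when $\kappa$ is a large fixed
power of $n$. The two halves of the proof explain the square root in the same way. A run
of length $N$ can resolve a range of scales that is polynomial in $N$. Each further range
multiplies the length of the run by a power of $n$. Thus $m$ ranges take $N=n^{\Theta(m)}$
equations and cover $\kappa=N^{\Theta(m)}=n^{\Theta(m^2)}$.

Several questions are not answered here. Our memory exponent $\delta$ tends to zero as $K$
grows, and we do not know whether \eqref{result} persists up to $n^{2-c}$ bits. The
constants in \eqref{result} are far apart, so the theorem says nothing new for small $K$.
For exact real data with $\sigma=0$, we have proved only the upper bound. The algorithm of
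\S\ref{step5} is not practical, and it would be interesting to find a Kaczmarz-type
iteration with the same dependence on $\kappa$.

Finally, it is essential that each equation is seen only once. When a fixed integer
system can be read repeatedly, it can be solved in linear space and polynomial time
regardless of its condition number \cite{LNY}. In this sense, the gap between one epoch
and many epochs exceeds every fixed polynomial.

\end{document}
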